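# Pólya's inequalities on spherical caps in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Freitas, Mao and Salavessa proved that the $n$-hemisphere satisfies Pólya's Neumann inequality, and satisfies the Dirichlet inequality up to the sharp constant $(n-1)(n-2)/6$. We extend both theorems to every spherical cap of radius $R\le\pi/2$. Our Dirichlet constant equals theirs at $R=\pi/2$, is better for every smaller $R$, and is asymptotically optimal for each $R$ as $n\to\infty$. As consequences, a cap in $\mathbb S^2$ satisfies either of Pólya's inequalities exactly when $R\le\pi/2$, and the Dirichlet inequality holds in all dimensions exactly when $R\le\arcsin(1/\sqrt3)$. The Neumann argument also covers hyperbolic balls and a general class of warped products. No proof uses a computer.

## 1. Introduction

For an $n$-dimensional Riemannian domain $\Omega$, let $\lambda_1\le\lambda_2\le\cdots$ and $0=\mu_0\le\mu_1\le\cdots$ be the Dirichlet and Neumann eigenvalues. Let $\omega_n$ be the volume of the Euclidean unit ball, and put
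$$L_n=\frac{\omega_n}{(2\pi)^n},\qquad C(\Omega)=(L_n|\Omega|)^{-2/n}.$$
Pólya's inequalities are
$$\textbf{(PD)}\quad \lambda_k\ge C(\Omega)k^{2/n}\ \text{ for all }k,\qquad\qquad \textbf{(PN)}\quad \mu_k\le C(\Omega)k^{2/n}\ \text{ for all }k.$$
The second is equivalent to $\#\{k\ge0:\mu_k<\lambda\}\ge L_n|\Omega|\lambda^{n/2}$ for all $\lambda>0$. For the hemisphere, $C(\mathbb S^n_+)=(n!)^{2/n}$.

### Previous results

Bérard and Besson [2] proved (PD) and (PN) for $\mathbb S^2_+$. Freitas, Mao and Salavessa [9, Theorems A, B, D] proved that $\mathbb S^n_+$ satisfies (PN) for every $n$, violates (PD) for $n\ge3$, and satisfies
$$\lambda_k(\mathbb S^n_+)\ge C(\mathbb S^n_+)k^{2/n}-\frac{(n-1)(n-2)}6\tag{1}$$
with the best possible constant. See also [3].

For Euclidean balls, (PD) in all dimensions and (PN) for the disc are due to Filonov, Levitin, Polterovich and Sher [6]. In higher dimensions (PN) was proved in 2026 by the same authors [7] and by Li [14]. Li then removed the computer-assisted steps [15]. Dai and Zhao [4] proved (PD), with a positive shift, for hyperbolic balls.

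For caps of radius less than $\pi/2$, two-term Weyl asymptotics give both inequalities for sufficiently large, unspecified $k$; see [16, Example 1.3.16] and the introduction of [10]. To my knowledge, neither inequality was known for all $k$ on such caps, and (PN) was not known for hyperbolic balls.

### New results

Throughout, $n\ge2$ and $B_R$ is a geodesic ball of radius $R$.

**Theorem 1 (Dirichlet).** *Let $B_R\subset\mathbb S^n$ with $0<R\le\pi/2$, and put $v=|B_R|/|\mathbb S^n_+|$. For $k\ge1$, let $K_k\ge1$ be the real solution of $K(K+1)\cdots(K+n-1)=n!\,k$. Then*
$$\lambda_k(B_R)+\frac{(n-1)^2}4\ \ge\ v^{-2/n}\Big(K_k+\frac{n-1}2\Big)^2.\tag{2}$$
*Consequently*
$$\lambda_k(B_R)\ \ge\ C(B_R)k^{2/n}+\frac{n^2-1}{12\sin^2R}-\frac{(n-1)^2}4 .\tag{3}$$
*In particular, (PD) holds if $\sin^2R\le\frac{n+1}{3(n-1)}$.*

At $R=\pi/2$, inequality (3) is exactly (1), and (2) is an equality whenever $K_k$ is an integer.

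**Theorem 2 (Neumann).** *(PN) holds for every ball $B_R\subset\mathbb S^n$ with $R\le\pi/2$, and for every ball in $\mathbb H^n$ or $\mathbb R^n$.*

In the Euclidean case only the proof is new.

**Theorem 3 (Sharpness).** *Let $B_R\subset\mathbb S^n$ with $0<R<\pi$.*

*(a) For $n=2$, each of (PD) and (PN) holds if and only if $R\le\pi/2$.*

*(b) For each fixed $R\le\pi/2$,*
$$\lim_{n\to\infty}\frac1{n^2}\inf_{k\ge1}\Big(\lambda_k(B_R)-C(B_R)k^{2/n}\Big)=\frac1{12\sin^2R}-\frac14 .$$

*(c) (PD) holds for every $n\ge2$ if and only if $R\le\arcsin(1/\sqrt3)$.*

We do not determine the exact range of admissible radii for a fixed $n\ge3$.

The proof of Theorem 2 also gives a version of Laptev's product theorem [13] for warped products.

**Theorem 4.** *Let $\Sigma$ be a $d$-dimensional Riemannian manifold of finite volume, with discrete Neumann spectrum, that satisfies (PN). Let $U\subset\mathbb R^m$ be a nonempty bounded open set, and let $f:U\to(0,\infty)$ be bounded and continuous. Assume that $d\ge2$, or that $d=m=1$ and $U$ is an interval. Then $U\times\Sigma$ with the metric $dx^2+f(x)^2g_\Sigma$ satisfies (PN), the $\mu_k$ being defined by min–max.*

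For example, take $\Sigma=\mathbb S^d_+$ with $d\ge2$, and any bounded open $U\subset\mathbb R^{m-1}\times(0,\infty)$. We obtain (PN) for the Euclidean half-solid of revolution
$$\{(x,y)\in\mathbb R^{m-1}\times\mathbb R^{d+1}:\ (x,|y|)\in U,\ y_{d+1}>0\}.$$

Finally, consider the lune $\mathbb L^n_{\pi/p}\subset\mathbb S^n$ of angle $\pi/p$, called a wedge in [9]. For integers $p$ and $n\ge9$, Freitas and Salavessa [10, Theorem D] proved that (PD) holds if $p\ge n-1$ and fails if $p<(0.1207\ldots)n$. They also found the optimal integers for $n\le50$. We treat real $p$ and find the exact asymptotic threshold. Put
$$I(a)=\exp\int_0^1\log(a+s)\,ds,\qquad c_*=\sup_{a\ge0}\Big(\sqrt{I(a)^2+\tfrac14}-a-\tfrac12\Big).$$
The value at $a=0$ is the constant $0.1207\ldots$ of [10]. Numerically, $c_*\approx0.124$.

**Theorem 5.** *Let $p\ge1$ be real. The lune $\mathbb L^n_{\pi/p}$ always satisfies (PN), and it satisfies (PD) if $p\ge(n+2)/3$. For every $\delta>0$ and all sufficiently large $n$, (PD) holds for all $p\ge(c_*+\delta)n$ and fails for all $p\le(c_*-\delta)n$.*

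## 2. Separation of variables

In curvature $\varepsilon=1,0,-1$, the metric of $B_R$ is $dr^2+f(r)^2g_{\mathbb S^{n-1}}$ with $f=\sin r,\ r,\ \sinh r$ respectively. Spherical harmonics of degree $\ell$ on $\mathbb S^{n-1}$ have eigenvalue $\tau_\ell$ and multiplicity $d_\ell$, where
$$\tau_\ell=\ell(\ell+n-2),\qquad d_\ell=e_\ell+e_{\ell-1},\qquad e_\ell=\binom{\ell+n-2}{n-2},\quad e_{-1}=0 .$$
Put
$$D_\ell=d_0+\dots+d_\ell=\binom{\ell+n}n-\binom{\ell+n-2}n .$$

The radial operator in sector $\ell$ is
$$\mathcal L_\ell=\partial_r^2+(n-1)\frac{f'}f\partial_r-\frac{\tau_\ell}{f^2}.$$
Let $u_\ell=r^\ell(1+O(r^2))$ be the power series solution of $\mathcal L_\ell u+\lambda u=0$. For a Dirichlet, Neumann or Robin condition, the eigenvalues in sector $\ell$ are the $\lambda$ for which $u_\ell$ satisfies that condition at $R$. Each is simple for the radial problem and is counted $d_\ell$ times for $B_R$.

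By Sturm's oscillation theorem, the number of Dirichlet eigenvalues $\le\lambda$ in sector $\ell$ equals the number $Z_\ell(R)$ of zeros of $u_\ell$ in $(0,R]$.

## 3. Proof of Theorem 1

We follow the strategy of [6]: bound the number of zeros by an action integral, then count lattice points. Here both estimates must be exact on the hemisphere, where (2) has infinitely many equality cases.

Fix $\lambda>0$ and $R\le\pi/2$. Put
$$\kappa=\sqrt{\lambda+\tfrac{(n-1)^2}4},\qquad \nu_\ell=\ell+\tfrac{n-2}2,\qquad G_R(\nu)=\frac1\pi\int_0^R\Big(\kappa^2-\frac{\nu^2}{\sin^2r}\Big)_+^{1/2}dr .$$
For $0<\nu<\kappa\sin R$, differentiation and the substitution $s=\nu\cot r/\sqrt{\kappa^2-\nu^2}$ give
$$G_R'(\nu)=-\frac1\pi\arccos\frac{\nu\cot R}{\sqrt{\kappa^2-\nu^2}}\in\big[-\tfrac12,0\big).\tag{4}$$
Thus $G_R$ is convex and decreases strictly to zero on $[0,\kappa\sin R]$. In particular, $G_{\pi/2}(\nu)=(\kappa-\nu)_+/2$.

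### Counting zeros

**Lemma 6.** $Z_\ell(R)\le\lfloor G_R(\nu_\ell)+\frac14\rfloor$.

*Proof.* Write $\nu=\nu_\ell$, $a=\kappa-\nu$ and $b=\kappa+\nu$. The function $y=(\sin r)^{(n-1)/2}u_\ell$ solves
$$y''+\Big(\kappa^2-\frac{\nu^2-1/4}{\sin^2r}\Big)y=0 .\tag{5}$$

*Step 1: values at the equator.* After multiplication by a constant, $y=\sqrt{\sin r}\;\mathsf P^{-\nu}_{\kappa-1/2}(\cos r)$, where $\mathsf P$ is the Ferrers function. By [5, 14.5.1–2],
$$y(\tfrac\pi2)=\frac{2^{-\nu}\sqrt\pi}{\Gamma(\frac b2+\frac34)\Gamma(\frac34-\frac a2)},\qquad y'(\tfrac\pi2)=\frac{2^{1-\nu}\sqrt\pi}{\Gamma(\frac b2+\frac14)\Gamma(\frac14-\frac a2)} .$$
The Dirichlet eigenvalues of the hemisphere in sector $\ell$ therefore occur at $a=2j-\frac12$, $j\ge1$. If $a\le0$, then $Z_\ell(\pi/2)=0$ and we are done.

Assume $a>0$ and put $\phi=\pi(\frac a2+\frac14)$. Then $Z_\ell(\pi/2)=\lfloor\phi/\pi\rfloor$. The reflection formula for $\Gamma$ gives, for some $c>0$,
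$$y(\tfrac\pi2)=c\sin\phi,\qquad y'(\tfrac\pi2)=c\,\rho\sqrt{ab}\,\cos\phi,\tag{6}$$
where
$$\rho=g(a)g(b),\qquad g(s)=\sqrt{\frac2s}\;\frac{\Gamma(\frac s2+\frac34)}{\Gamma(\frac s2+\frac14)} .$$

We have $g(s)^2g(s+1)^2=1+\frac1{4s(s+1)}$, which is strictly decreasing. Hence $g(s)>g(s+2)$. Since $g\to1$ at infinity, $g>1$. The same identity then gives $g(s)^2<1+\frac1{4s^2}$. As $\rho\le\frac12(g(a)^2+g(b)^2)$,
$$1<\rho<1+\tfrac18(a^{-2}+b^{-2}).\tag{7}$$

*Step 2: Liouville transformation.* Let $r_0=\arcsin(\nu/\kappa)$. On $(r_0,\pi/2]$ put
$$S=\sin^{-2}r,\qquad p=\sqrt{\kappa^2-\nu^2S},\qquad \xi=\int_r^{\pi/2}p,\qquad z=p^{1/2}y .$$
Let dots denote derivatives in $\xi$. Equation (5) becomes $\ddot z+(1+V)z=0$, with
$$V=\frac S{4p^2}+p^{-3/2}(p^{-1/2})''=\frac S{4p^2}+\frac{\nu^2S(3S-2)}{2p^4}+\frac{5\nu^4S^2(S-1)}{4p^6}.$$
As $\xi$ increases, $S\ge1$ increases and $p$ does not increase. Hence $\dot V\ge0$.

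At $r=\pi/2$ we have $S=1$, $p^2=ab$ and $p'=0$. Therefore
$$V(0)=\frac{\kappa^2+\nu^2}{4a^2b^2}=\tfrac18(a^{-2}+b^{-2}).$$
By (6), $(z(0),\dot z(0))$ is a positive multiple of $(\sin\phi,-\rho\cos\phi)$.

*Step 3: an amplitude bound.* Let $\zeta$ solve the same equation as $z$, with $\zeta(0)=\rho^{-1/2}$ and $\dot\zeta(0)=i\rho^{1/2}$. Since $\operatorname{Im}(\bar\zeta\dot\zeta)\equiv1$, we may write $\zeta=Ae^{i\psi}$ with $A>0$ and $\psi(0)=0$. Then
$$\dot\psi=A^{-2},\qquad \ddot A+(1+V)A=A^{-3},\qquad A(0)=\rho^{-1/2}<1,\qquad\dot A(0)=0 .$$
Comparing initial values shows that $z$ is a positive multiple of $A\sin(\phi-\psi)$.

Consider the Sonin-type energy
$$E=\dot A^2+(A^{-1}-A)^2-V(1-A^2).$$
It satisfies $\dot E=-\dot V(1-A^2)$, and by (7),
$$E(0)=(1-\rho^{-1})\big(\rho-1-V(0)\big)<0 .$$
Suppose there were a first point at which $A=1$. Then $E$ would be nonincreasing up to that point, but would equal $\dot A^2\ge0$ there, a contradiction. So $A<1$ throughout, and hence $\psi(\xi)\ge\xi$.

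*Step 4: conclusion.* Let $R>r_0$. Zeros of $y$ in $(R,\pi/2]$ correspond to multiples of $\pi$ in $(\phi-\psi(\xi(R)),\phi]$. Subtracting their number from $Z_\ell(\pi/2)=\lfloor\phi/\pi\rfloor$ gives
$$Z_\ell(R)=\Big\lfloor\frac{\phi-\psi(\xi(R))}\pi\Big\rfloor\le\Big\lfloor\frac{\phi-\xi(R)}\pi\Big\rfloor=\big\lfloor G_R(\nu)+\tfrac14\big\rfloor .$$
The last equality uses $G_{\pi/2}(\nu)=a/2$. If $R\le r_0$, apply this bound at a radius slightly larger than $r_0$ to get $Z_\ell(R)=0$. ∎

### A sharp lattice inequality

Put
$$H(u)=\prod_{i=0}^{n-1}\Big(u-\frac{n-1}2+i\Big).$$
Then $n!\,D_\ell=H(z+1)-H(z-1)$ for $z=\ell+\frac{n-1}2$.

**Lemma 7.** *Let $x:[0,\infty)\to[0,\infty)$ be continuous and convex, vanish on $[Y,\infty)$, and have left derivative at most $-2$ on $(0,Y]$. Let $1\le J\le Y+\frac14$ be an integer, and let $\ell_1,\dots,\ell_J\ge0$ be integers with $x(j-\frac14)\ge\nu_{\ell_j}$. Put*
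$$\kappa_*=\Big(2n\int_0^\infty x(y)^{n-1}dy\Big)^{1/n}.$$
*Then $\kappa_*>\frac{n-1}2$ and $n!\sum_{j=1}^JD_{\ell_j}\le H(\kappa_*)$.*

*Proof.* The zeros $r_1<\dots<r_{n-1}$ of $H'$ are real, symmetric about $0$, and less than $\frac{n-1}2$. Also $r_{n-1}>\frac{n-3}2$ and $H(r_{n-1})<0$. Define
$$\widehat H(u)=H(\max\{u,r_{n-1}\}),\qquad h(u)=\widehat H'(u)=n\prod_i(u-r_i)_+,\qquad\Phi(W)=\widehat H(W^{1/n}).$$
The function $h$ is convex, being a product of nonnegative nondecreasing convex functions. By the symmetry of the $r_i$,
$$\Phi'(u^n)=\prod_i(1-r_i^2/u^2)^{1/2}\qquad(u>r_{n-1}),$$
while $\Phi'(u^n)=0$ for $0<u<r_{n-1}$. So $\Phi$ is nondecreasing and convex on $[0,\infty)$.

Fix $\ell\ge0$, and put $t=\nu_\ell$ and $z=t+\frac12$. For $\sigma\ge1$ let
$$\alpha(\sigma)=\sigma^{-1}\big(t+\tfrac32\sigma\big)^n,\qquad\beta(\sigma)=\sigma^{-1}\big(t-\tfrac12\sigma\big)_+^n .$$
We claim that
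$$\Phi(\alpha(\sigma))-\Phi(\beta(\sigma))\ge n!\,D_\ell,\tag{8}$$
$$\Phi(\alpha(\sigma))\ge n!\,D_\ell .\tag{9}$$

To prove (8), put $q=\sigma^{1/n}$. Since $0\le q-1\le(\sigma-1)/n$, we have $(q-1)r_i\le(\sigma-1)/2$. The function $\widehat H$ is constant on $(-\infty,0]$, so
$$\begin{aligned}\Phi(\alpha)-\Phi(\beta)&=\int_{(t-\sigma/2)/q}^{(t+3\sigma/2)/q}h(u)\,du=n\int_{-1}^1\prod_i\big(t+\tfrac\sigma2+\sigma\eta-qr_i\big)_+\,d\eta\\&\ge\int_{-1}^1h(z+\sigma\eta)\,d\eta\ \ge\int_{-1}^1h(z+\eta)\,d\eta=\widehat H(z+1)-\widehat H(z-1).\end{aligned}$$
The second inequality uses the convexity of $h$. For $\ell\ge1$ the last expression equals $n!\,D_\ell$. For $\ell=0$ it is larger, because $\widehat H(z-1)<0=H(z-1)$. This proves (8).

It suffices to prove (9) at the minimiser of $\alpha$ on $[1,\infty)$, which is
$$\sigma_*=\max\Big\{1,\frac{2t}{3(n-1)}\Big\}.$$
If $\sigma_*=1$, then $\Phi(\alpha(\sigma_*))=H(z+1)\ge n!\,D_\ell$. Otherwise
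$$\beta(\sigma_*)^{1/n}=\sigma_*^{1-1/n}\,\frac{3n-4}2\ge\frac{n-1}2 .$$
Hence $\Phi(\beta(\sigma_*))\ge0$, and (9) follows from (8).

Now put $W_j=2n\int_j^\infty x^{n-1}$. For $1\le j\le J$, take $\ell=\ell_j$ above. A supporting line at $j-\frac14$ gives some $\sigma\ge1$ such that
$$x(y)\ge\big(t+2\sigma(j-\tfrac14-y)\big)_+\qquad\text{for all }y\ge0 .$$
Integrating the $(n-1)$st power gives $W_j\ge\beta(\sigma)$ and $W_{j-1}-W_j\ge\alpha(\sigma)-\beta(\sigma)$. Since $\Phi$ is convex and nondecreasing, (8) and (9) yield
$$\Phi(W_{j-1})-\Phi(W_j)\ge n!\,D_{\ell_j},\qquad\Phi(W_{j-1})\ge n!\,D_{\ell_j}.$$
Add the first inequality for all $j<J$ to the second for $j=J$. This gives
$$\widehat H(\kappa_*)=\Phi(W_0)\ge n!\sum_jD_{\ell_j}>0 .$$
Positivity forces $\kappa_*>\frac{n-1}2$, where $\widehat H=H$. ∎

### Completion of the proof

Take $\lambda=\lambda_k(B_R)$ and $Y=G_R(0)$. Let $x$ be the inverse of $G_R:[0,\kappa\sin R]\to[0,Y]$, extended by zero. By (4), $x$ is a function of the kind required in Lemma 7.

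Put $J=\lfloor G_R(\nu_0)+\frac14\rfloor$, and let $\ell_j$ be the largest $\ell$ with $G_R(\nu_\ell)\ge j-\frac14$. Lemmas 6 and 7 give $J\ge1$ and
$$k\le\sum_\ell d_\ell\big\lfloor G_R(\nu_\ell)+\tfrac14\big\rfloor=\sum_{j=1}^JD_{\ell_j}\le\frac{H(\kappa_*)}{n!}.$$

By Fubini's theorem and the substitution $\nu=\kappa s\sin r$,
$$\kappa_*^n=2n\int_0^\infty G_R(\nu)\,d(\nu^{n-1})=c_n\kappa^n\int_0^R\sin^{n-1}r\,dr,$$
where $c_n$ depends only on $n$. For $R=\pi/2$ we have $x(y)=(\kappa-2y)_+$, so $\kappa_*=\kappa$. Hence in general $\kappa_*=v^{1/n}\kappa$. Since $H$ increases on $[\frac{n-1}2,\infty)$, we obtain $v^{1/n}\kappa\ge K_k+\frac{n-1}2$. This is (2).

For $u=K_k+\frac{n-1}2$, the arithmetic–geometric mean inequality gives (compare [9, Lemma A.1])
$$(n!\,k)^{2/n}=\prod_{i=0}^{n-1}\Big(u^2-\big(i-\tfrac{n-1}2\big)^2\Big)^{1/n}\le u^2-\frac{n^2-1}{12}.$$
Also $C(B_R)=(n!/v)^{2/n}$. Finally $v\le\sin^nR$, because
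$$\int_0^R\sin^{n-1}r\,dr=\sin^nR\int_0^1\frac{s^{n-1}\,ds}{\sqrt{1-s^2\sin^2R}}$$
and the last integral increases with $R$. Inserting these three facts in (2) proves (3). ∎

## 4. Proofs of Theorems 2 and 4

We use two classical inequalities.

* **Araki–Lieb–Thirring** [1]. For bounded operators $P,Q\ge0$ on a Hilbert space and $q\ge1$,
$$\operatorname{tr}(P^{1/2}QP^{1/2})^q\le\operatorname{tr}(P^{q/2}Q^qP^{q/2}).$$
* **Glaser–Grosse–Martin and Schmincke** [11, 17]. If $0\le W\in C_c^\infty(\mathbb R)$ and $-s_1^2<-s_2^2<\cdots$ (with $s_j>0$) are the negative eigenvalues of $-d^2/dt^2-W$ on $\mathbb R$, then
$$\sum_js_j\ge\frac14\int_{\mathbb R}W .$$

### A lower bound for angular thresholds

Let $U,f,d,m$ be as in Theorem 4, and fix $\lambda>0$. On the space
$$\mathcal V=\Big\{w\in H^1_{\rm loc}(U):\int_U\big(f^d|\nabla w|^2+f^{d-2}|w|^2\big)<\infty\Big\}$$
consider the quadratic forms
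$$\mathfrak a[w]=\int_Uf^d\big(\lambda|w|^2-|\nabla w|^2\big),\qquad\mathfrak b[w]=\int_Uf^{d-2}|w|^2 .$$
For $\tau\ge0$, let $\mathfrak n(\tau)$ be the supremum of the dimensions of subspaces of $\mathcal V$ on which $\mathfrak a-\tau\mathfrak b$ is positive definite. Put $t_j=\sup\{\tau\ge0:\mathfrak n(\tau)\ge j\}$, with $\sup\emptyset=0$. Since $\mathfrak n$ is nonincreasing,
$$\mathfrak n(\tau)\ge\#\{j\ge1:t_j>\tau\}.\tag{10}$$

**Proposition 8.** $\displaystyle L_d\sum_{j\ge1}t_j^{d/2}\ge L_{m+d}\,\lambda^{(m+d)/2}\int_Uf^d$.

*Proof for $d\ge2$.* We use Kröger's plane-wave trial functions [12]. The treatment of the weight is modelled on the variational formula for Rényi entropies of Frank and Lieb [8].

Put $\gamma=d/2$, and take a cube $Q\supset U$ of side $s$. Let $\mathcal E\subset L^2(Q)$ be spanned by the orthonormal functions
$$\varphi_\xi=s^{-m/2}e^{i\xi\cdot x},\qquad\xi\in\tfrac{2\pi}s\mathbb Z^m,\quad|\xi|^2<\lambda .$$
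Define $P\varphi_\xi=(\lambda-|\xi|^2)^{\gamma-1}\varphi_\xi$, and $P=0$ on $\mathcal E^\perp$.

Let $A$ and $B$ be the operators on $\mathcal E$ representing $w\mapsto\mathfrak a[w|_U]$ and $w\mapsto\mathfrak b[w|_U]$. A nonzero trigonometric polynomial cannot vanish on $U$, so $B>0$. On $\mathcal E$ set
$$X=B^{-1/2}AB^{-1/2},\qquad Y=B^{1/2}PB^{1/2}\ge0 .$$
By the definition of $t_j$, the $j$th largest eigenvalue of $X$ is at most $t_j$.

Computing the trace in the basis $\varphi_\xi$ gives
$$\operatorname{tr}(XY)=\operatorname{tr}(AP)=s^{-m}\sum_\xi(\lambda-|\xi|^2)^\gamma\int_Uf^d=:T>0 .$$
Hölder's inequality for Schatten norms, with $1/\gamma+1/q=1$, gives
$$T\le\operatorname{tr}(X_+Y)\le\|X_+\|_\gamma\|Y\|_q .$$

The operator $Y$ has the same nonzero eigenvalues as $P^{1/2}FP^{1/2}$, where $F$ is multiplication by $f^{d-2}\mathbf 1_U$ on $L^2(Q)$. If $d=2$, then $\|Y\|_\infty\le1$. If $d>2$, then $(d-2)q=d$ and $(\gamma-1)q=\gamma$, so the Araki–Lieb–Thirring inequality gives
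$$\operatorname{tr}Y^q\le\operatorname{tr}(P^{q/2}F^qP^{q/2})=T .$$
In both cases $\sum_jt_j^\gamma\ge\operatorname{tr}X_+^\gamma\ge T$. To finish, let $s\to\infty$ and use
$$L_d(2\pi)^{-m}\int_{\mathbb R^m}(\lambda-|\xi|^2)_+^{d/2}\,d\xi=L_{m+d}\lambda^{(m+d)/2}.$$

*Proof for $d=m=1$.* The variable $t=\int dx/f$ ranges over an interval $J$, possibly unbounded. In this variable
$$\mathcal V=H^1(J),\qquad\mathfrak a[w]=\int_J(\lambda f^2|w|^2-|w_t|^2)\,dt,\qquad\mathfrak b[w]=\int_J|w|^2dt .$$
Take $W\in C_c^\infty(J)$ with $0\le W\le\lambda f^2$. Let $w\ne0$ lie in the span of the first $j$ bound states of $-d^2/dt^2-W$ on $\mathbb R$. For $0\le\tau<s_j^2$,
$$(\mathfrak a-\tau\mathfrak b)[w|_J]\ge\int_{\mathbb R}\big(W|w|^2-|w_t|^2-\tau|w|^2\big)\,dt>0 .$$
Thus $t_j\ge s_j^2$, and so $\sum_jt_j^{1/2}\ge\frac14\int W$. Taking the supremum over $W$ gives $\sum_jt_j^{1/2}\ge\frac\lambda4\int_Uf\,dx$. This is the claim, since $L_2/L_1=\frac14$. ∎

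**Proof of Theorem 4.** Let $Y_i$ be orthonormal Neumann eigenfunctions of $\Sigma$. For a finite sum $u=\sum_iw_iY_i$ with $w_i\in\mathcal V$,
$$\int_{U\times\Sigma}\big(\lambda|u|^2-|\nabla u|^2\big)=\sum_i\big(\mathfrak a-\mu_i(\Sigma)\mathfrak b\big)[w_i].$$
By min–max, the number of $\mu_k(U\times\Sigma)$ below $\lambda$ is at least $\sum_i\mathfrak n(\mu_i(\Sigma))$. Using (10), then (PN) for $\Sigma$, then Proposition 8,
$$\sum_i\mathfrak n(\mu_i(\Sigma))\ge\sum_j\#\{i:\mu_i(\Sigma)<t_j\}\ge L_d|\Sigma|\sum_jt_j^{d/2}\ge L_{m+d}\lambda^{(m+d)/2}|\Sigma|\int_Uf^d .$$
Since $|\Sigma|\int_Uf^d$ is the volume of the warped product, this is (PN). ∎

### Balls

Theorem 4 does not apply directly to a ball, because $\mathbb S^{n-1}$ violates (PN). We instead compare the ball with a half-ball doubled across its curved boundary, which has the same volume.

Let $N_\ell^{\rm N}$ and $N_\ell^{\rm D}$ count the Neumann and Dirichlet eigenvalues $<\lambda$ of the radial problem in sector $\ell$.

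**Lemma 9.** *If $f'(R)\ge0$, then $N^{\rm N}_{\ell+1}\ge N^{\rm D}_\ell$.*

*Proof.* We use the classical ladder operators. Put $h=f'/f$, so that $h'=-f^{-2}$ and $h^2=f^{-2}-\varepsilon$. Let
$$A_-=\partial_r+(\ell+n-1)h,\qquad A_+=\partial_r-\ell h .$$
Direct computation gives
$$A_-A_+=\mathcal L_\ell+\varepsilon\ell(\ell+n-1),\qquad A_+A_-=\mathcal L_{\ell+1}+\varepsilon\ell(\ell+n-1).$$
Hence $A_-\mathcal L_{\ell+1}=\mathcal L_\ell A_-$. Comparing leading terms at $r=0$ gives $A_-u_{\ell+1}=(2\ell+n)u_\ell$.

So the Dirichlet eigenvalues in sector $\ell$ are exactly the eigenvalues in sector $\ell+1$ for the Robin condition
$$u'(R)+(\ell+n-1)h(R)\,u(R)=0 .$$
The Robin parameter is nonnegative. By min–max, each of these eigenvalues is at least the corresponding Neumann eigenvalue. ∎

**Proof of Theorem 2.** In all the cases considered, $f'(R)\ge0$. Apply Proposition 8 with $d=n-1$, $U=(0,2R)$ and the function $r\mapsto f(\min\{r,2R-r\})$.

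The forms $\mathfrak a$ and $\mathfrak b$ split over functions that are even or odd about $R$. Let $Y$ be a spherical harmonic of degree $\ell$. For $w\in\mathcal V$, the function $w(r)Y$ belongs to $H^1(B_R)$, because a point is removable for $H^1$ when $n\ge2$. If $w$ is odd, it belongs to $H^1_0(B_R)$. Hence min–max gives
$$\mathfrak n(\tau_\ell)\le N^{\rm N}_\ell+N^{\rm D}_\ell .\tag{11}$$

For $t>0$, let $l\ge1$ be the least integer with $\tau_l\ge t$. Since $(l+i)(l+n-2-i)\ge\tau_l$ for $0\le i\le n-2$,
$$\sum_{\ell:\,\tau_\ell<t}e_\ell=\frac{l(l+1)\cdots(l+n-2)}{(n-1)!}\ge\frac{t^{(n-1)/2}}{(n-1)!}=\tfrac12|\mathbb S^{n-1}|\,L_{n-1}\,t^{(n-1)/2}.\tag{12}$$
This is (PN) for $\mathbb S^{n-1}_+$, as in [9].

Now use, in order, $d_\ell=e_\ell+e_{\ell-1}$, Lemma 9, (11), (10), (12) and Proposition 8:
$$\begin{aligned}\#\{k:\mu_k(B_R)<\lambda\}&=\sum_\ell e_\ell\big(N^{\rm N}_\ell+N^{\rm N}_{\ell+1}\big)\ge\sum_\ell e_\ell\big(N^{\rm N}_\ell+N^{\rm D}_\ell\big)\\&\ge\sum_\ell e_\ell\,\mathfrak n(\tau_\ell)\ge\sum_j\sum_{\ell:\,\tau_\ell<t_j}e_\ell\\&\ge\tfrac12|\mathbb S^{n-1}|\,L_{n-1}\sum_jt_j^{(n-1)/2}\\&\ge\tfrac12|\mathbb S^{n-1}|\,L_n\lambda^{n/2}\cdot2\int_0^Rf^{n-1}=L_n|B_R|\lambda^{n/2}.\end{aligned}$$
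This is (PN). ∎

## 5. Proof of Theorem 3

**(a)** For $R\le\pi/2$, apply Theorems 1 and 2. Now let $c=\cos R<0$ and $\theta=1/(1-c)<1$, so that $C(B_R)=2\theta$.

The Dirichlet trial function $\cos r-c$ gives
$$\lambda_1\le\frac{\int_c^1(1-s^2)\,ds}{\int_c^1(s-c)^2\,ds}=\frac{2+c}{1-c}<2\theta .$$
So (PD) fails.

For the Neumann problem, put $y=1-\theta(1-\cos r)$. Then $y(R)=0$, and $y>\cos r$ on $(0,R]$. Let $u\not\equiv0$ be real and smooth on $[0,R]$ with $u(0)=0$. Expanding $\int_0^R(u'-yu/\sin r)^2\sin r\,dr\ge0$ and integrating by parts gives
$$\int_0^R\Big(u'^2+\frac{u^2}{\sin^2r}\Big)\sin r\,dr\ge\theta\int_0^R\Big(1+\frac{1+y}{1+\cos r}\Big)u^2\sin r\,dr>2\theta\int_0^Ru^2\sin r\,dr .$$
Thus every Neumann eigenvalue in a sector $\ell\ge1$ exceeds $2\theta$.

The derivative of a nonconstant radial Neumann eigenfunction solves the equation of sector $1$ with the same eigenvalue, and it vanishes at $0$ and $R$. So that eigenvalue also exceeds $2\theta$. Hence $\mu_1>C(B_R)$, and (PN) fails.

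**(b)** The lower bound for the limit follows from (3). For the upper bound, Stirling's formula gives
$$\frac1n\left[n!\binom{\lfloor an\rfloor+n-1}{n-1}\right]^{1/n}\longrightarrow I(a),\tag{13}$$
uniformly for $a$ in bounded subsets of $[0,\infty)$.

Fix a positive integer $a$, a radius $R'\in(0,R)$, and $\chi\in C_c^\infty(R',R)$ with $\int\chi^2=1$. Use the trial functions $(\sin r)^{-(n-1)/2}\chi(r)Y$, where $Y$ is any sum of spherical harmonics of degree at most $an$. They form a space of dimension $D_{an}\ge k:=\binom{an+n-1}{n-1}$. By (5) and min–max,
$$\lambda_k\le\int\chi'^2+\frac{n^2(a+\frac12)^2}{\sin^2R'}-\frac{(n-1)^2}4 .$$
Since $v^{1/n}\to\sin R$, formula (13) gives $n^{-2}C(B_R)k^{2/n}\to I(a)^2/\sin^2R$. Let $n\to\infty$ and then $R'\to R$. The upper limit in (b) is at most
$$\frac{(a+\frac12)^2-I(a)^2}{\sin^2R}-\frac14 .$$
With $b=a+\frac12$,
$$I(a)^2=b^2\exp\int_{-1/2}^{1/2}\log\Big(1-\frac{s^2}{b^2}\Big)ds=b^2-\frac1{12}+O(b^{-2}).$$
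Letting $a\to\infty$ proves (b).

**(c)** If $R\le\arcsin(1/\sqrt3)$, the additive constant in (3) is at least $(n-1)/2>0$. If $\arcsin(1/\sqrt3)<R\le\pi/2$, then (b) shows that (PD) fails for all large $n$. If $R>\pi/2$, it fails for $n=2$ by (a). ∎

## 6. Proof of Theorem 5

The open lune $\mathbb L^n_{\pi/p}$ is $(0,\pi)\times\mathbb L^{n-1}_{\pi/p}$ with warping function $\sin r$, and $\mathbb L^1_{\pi/p}$ is an interval. Intervals satisfy (PN), so Theorem 4 gives (PN) by induction on $n$.

Repeated separation of variables, using Gegenbauer polynomials, shows that the Dirichlet eigenvalues are $K(K+n-1)$ with
$$K=mp+j_1+\dots+j_{n-1},$$
one for each choice of integers $m\ge1$ and $j_i\ge0$. The number of eigenvalues up to $K(K+n-1)$ is therefore
$$N(K)=\sum_{1\le m\le K/p}\binom{\lfloor K-mp\rfloor+n-1}{n-1}.$$
So (PD) is equivalent to
$$(n!\,p\,N(K))^{2/n}\le K(K+n-1)\qquad\text{for all real }K\ge p.\tag{14}$$

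Put $\kappa=K+\frac{n-1}2$ and $q=p-1$. Apply the arithmetic–geometric mean inequality to each binomial coefficient. Then apply the midpoint inequality to the convex function $u_+^{n-1}$ on intervals of length $p$. This gives
$$n!\,p\,N(K)\le np\sum_{m\ge1}\big(\kappa+\tfrac12-mp\big)_+^{n-1}\le\big(\kappa-\tfrac q2\big)^n .$$
Since $K(K+n-1)=\kappa^2-\frac{(n-1)^2}4$, the inequality in (14) holds whenever
$$4\kappa q\ge q^2+(n-1)^2 .\tag{15}$$
As $\kappa\ge q+\frac{n-1}2$, the left side of (15) minus the right side is at least $(3q-n+1)(q+n-1)$. This proves (PD) for $p\ge(n+2)/3$.

For the last assertion we may therefore assume $1\le p\le n$. Write $K=p+an$. The sum $N(K)$ lies between its first term and $K/p$ times that term. By (13), uniformly for such $p$ and bounded $a$,
$$\frac{K(K+n-1)-(n!\,p\,N(K))^{2/n}}{n^2}=\Big(a+\frac pn+\frac12\Big)^2-\frac14-I(a)^2+o(1).\tag{16}$$

Suppose $p\le(c_*-\delta)n$. Choose a fixed $a$ at which the expression defining $c_*$ exceeds $c_*-\delta/2$. Then (16) is negative for large $n$, and (14) fails.

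Suppose $p\ge(c_*+\delta)n$. For large $n$, (16) is positive on $0\le a\le5$. Also $q\ge n/10$ for large $n$, because $c_*>0.12$. So for $a>5$ we have $4\kappa q\ge2n^2$, which implies (15). Hence (14) holds for all $K\ge p$. ∎

## References

1. H. Araki, *On an inequality of Lieb and Thirring*, Lett. Math. Phys. 19 (1990), 167–170.
2. P. Bérard, G. Besson, *Spectres et groupes cristallographiques II: domaines sphériques*, Ann. Inst. Fourier 30 (1980), 237–248.
3. D. Buoso, P. Luzzini, L. Provenzano, J. Stubbe, *Semiclassical estimates for eigenvalue means of Laplacians on spheres*, arXiv:2205.14537.
4. G. Dai, L. Zhao, *Pólya's conjecture for hyperbolic balls and Berezin–Li–Yau type inequalities*, arXiv:2611.13910.
5. *NIST Digital Library of Mathematical Functions*, Chapter 14.
6. N. Filonov, M. Levitin, I. Polterovich, D. A. Sher, *Pólya's conjecture for Euclidean balls*, Invent. Math. 234 (2023), 129–169.
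7. N. Filonov, M. Levitin, I. Polterovich, D. A. Sher, preprint on higher-dimensional Neumann balls (2026), as described in [15, §1.1].
8. R. L. Frank, E. H. Lieb, *Monotonicity of a relative Rényi entropy*, J. Math. Phys. 54 (2013), 122201.
9. P. Freitas, J. Mao, I. Salavessa, *Pólya-type inequalities on spheres and hemispheres*, arXiv:2204.07277.
10. P. Freitas, I. Salavessa, *Spherical n-lunes: billiards and eigenvalues*, arXiv:2608.09557.
11. V. Glaser, H. Grosse, A. Martin, *Bounds on the number of eigenvalues of the Schrödinger operator*, Comm. Math. Phys. 59 (1978), 197–212.
12. P. Kröger, *Upper bounds for the Neumann eigenvalues on a bounded domain in Euclidean space*, J. Funct. Anal. 106 (1992), 353–357.
13. A. Laptev, *Dirichlet and Neumann eigenvalue problems on domains in Euclidean spaces*, J. Funct. Anal. 151 (1997), 531–545.
14. Y. Li, *Pólya's conjecture for the Neumann eigenvalues on Euclidean balls*, arXiv:2607.25958.
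15. Y. Li, *Pólya's conjecture for Neumann eigenvalues of spherical shells*, arXiv:2610.31464.
16. Yu. Safarov, D. Vassiliev, *The Asymptotic Distribution of Eigenvalues of Partial Differential Operators*, Amer. Math. Soc., 1997.
17. U.-W. Schmincke, *On Schrödinger's factorization method for Sturm–Liouville operators*, Proc. Roy. Soc. Edinburgh Sect. A 80 (1978), 67–84.
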